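\documentclass[10pt]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\p}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Edge}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Vcal}{\mathcal{V}}
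\newcommand{\Wcal}{\mathcal{W}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Uniqueness of planar gradient Gibbs measures\\ for disordered monotone potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study gradient fields on $\Z^2$ with i.i.d.\ random potentials $V_e$ that are continuous, even, strictly increasing on $[0,\infty)$, and satisfy
\begin{align*}
\int_\R e^{-V_e(s)}\,\d s<\infty .
\end{align*}
For generic disorder, which may be arbitrarily weak, we prove that there is exactly one flat shift covariant gradient Gibbs measure. Flatness is a form of zero tilt that makes sense without moments. No convexity, smoothness, ellipticity or moment bound is assumed. For mixtures of Gaussians it is enough that the disorder can take two ordered values. This contains the theorem of Buchholz and Cotar, which concerns exponential tilts of a uniformly elliptic mixture of Gaussians. For general potentials we use the plaquette condition, in place of ordered extremal states, to turn the Aizenman-Wehr argument into a uniqueness statement.
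\end{abstract}

\section{Introduction}

A gradient field is a random height function $\p:\Z^d\to\R$ whose energy depends only on the increments $\eta=\nabla\p$. Its formal law is
\begin{align}
\frac1Z\exp\Big(-\sum_{e}V_e(\eta_e)\Big)\prod_{x\in\Z^d}\d\p(x),
\end{align}
where $e$ runs over the nearest neighbor edges. In the plane the heights delocalize. The natural objects in infinite volume are then the gradient Gibbs measures, that is, the laws of $\eta$ that solve the DLR equations.

If all $V_e$ equal one potential with $0<c\le V''\le C$, Funaki and Spohn \cite{FS} proved that each tilt carries exactly one ergodic gradient Gibbs measure. Cotar and K\"ulske \cite{CK1,CK2} developed the corresponding theory for random potentials. Without convexity the tilt no longer determines the measure. Biskup and Koteck\'y \cite{BK} found two ergodic measures of zero tilt on $\Z^2$ for a mixture of Gaussians,
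\begin{align}\label{eq:GM}
e^{-V(s)}=\int_{(0,\infty)}\rho(\d\kappa)\,e^{-\kappa s^2/2}.
\end{align}
These potentials are accessible through a random conductance model \cite{BS,B}, but the class is rigid. For instance, it is not preserved by a change of temperature. A much larger class consists of the monotone potentials, which are only required to be even and increasing on $[0,\infty)$. Cluster algorithms for them were studied in \cite{CP}. Under further assumptions, localization was proved in \cite{Se} and Gaussian scaling limits in \cite{BCS}.

According to Imry and Ma \cite{IM}, quenched disorder should destroy phase coexistence in two dimensions. The rigorous form of this prediction is due to Aizenman and Wehr \cite{AW}. For a general system it only concerns the observable to which the disorder couples. For example, Dario, Harel and Peled \cite{DHP} show that all translation covariant states of a spin system with bounded interactions agree on the thermal mean of this observable. Uniqueness of the state is usually deduced from correlation inequalities that provide a largest and a smallest state.

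Buchholz and Cotar \cite{BC} followed this route for gradient fields. They consider \eqref{eq:GM} with $\rho$ replaced by $e^{\xi_e\kappa}\rho(\d\kappa)$, where $\rho$ has compact support in $(0,\infty)$ and the $\xi_e$ are i.i.d., not constant, and have all exponential moments. They prove that there is a unique shift covariant gradient Gibbs measure whose annealed measure is ergodic, has zero tilt, and has $2+\eps$ moments. To our knowledge this is the only earlier result on uniqueness caused by disorder for non-convex gradient fields. The representation \eqref{eq:GM} supplies the correlation inequalities in their proof. The compact support is used to bound boundary effects and to apply elliptic regularity.

In this paper we prove uniqueness for general monotone potentials, provided that the disorder can move the potential in a dense set of directions. For mixtures of Gaussians we only need two ordered values of the disorder, and we remove the assumptions of \cite{BC} on the support and on the moments.

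The proof has three ingredients. First, a monotone potential is a mixture of hard constraints $|\eta_e|\le a_e$, as used in \cite{CP} and \cite{BCS}. This gives a boundary effect of surface order. Second, the martingale method of \cite{AW} shows that any two metastates have the same averaged free energy under local changes of the potentials. Related conclusions for spin systems appear in \cite{ANSW,DHP}. We continue this identity analytically and test it with rapidly oscillating potentials whose frequencies form a divergence free flow. By the plaquette condition the oscillations resonate, and this reveals the joint law of the gradients. This is the main new step. Third, we compare any flat state with a free boundary measure at a cost of less than volume order. Here we take maxima and minima of surfaces, in the spirit of \cite{Sh}, and need no regularity theory.

Section~\ref{sec:main} gives the definitions and the main theorem. Section~\ref{sec:mix} contains the finite volume estimates and Section~\ref{sec:AW} the Aizenman-Wehr argument. In Section~\ref{sec:rel} we pass to arbitrary flat states and complete the proof.

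\section{Gradient Gibbs measures with random monotone potentials}\label{sec:main}

Let $\Edge$ be the set of edges of $\Z^2$, oriented in the positive coordinate directions. For $I\subset\Z^2$ let $\Edge(I)$ be the set of edges with both endpoints in $I$, and let $\partial I$ be the inner vertex boundary. A gradient field on a connected set $I$ is an element of $\R^I/\R$. We describe it by the heights $\p$ or by $\eta=\nabla\p$. For finite $I$, Lebesgue measure on this space is defined by fixing the height of one vertex. A \emph{box} is a translate of $\Lambda_n=[-n,n]^2\cap\Z^2$ with $n\ge1$. An \emph{$n$-circuit} is a self-avoiding nearest neighbor cycle in $\Lambda_{2n}\setminus\Lambda_n$ that surrounds $\Lambda_n$.

Let $\Vcal$ be the set of continuous even functions $U:\R\to\R$ with $U(0)=0$ that are strictly increasing on $[0,\infty)$ and satisfy $\int e^{-U}<\infty$. We use the metric
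\begin{align*}
\|e^{-U}-e^{-U'}\|_\infty+\|e^{-U}-e^{-U'}\|_{1}.
\end{align*}
Then $\Vcal$ is a $G_\delta$ subset of a separable Banach space and hence Polish. The disorder $V=(V_e)_{e\in\Edge}$ has law $\P=\nu^{\otimes\Edge}$, where $\nu$ is a Borel probability measure on $\Vcal$. We always write $w_e=e^{-V_e}$ and $w_e'=e^{-V_e'}$.

\begin{definition}[Shift covariant gradient Gibbs measure]
A law on gradient fields on $\Z^2$ is a gradient Gibbs measure for $V$ if, for each finite $J\subset\Z^2$, it is invariant under resampling $\p_J$ from the density proportional to $\prod_{e\cap J\neq\emptyset}w_e(\eta_e)$. A measurable family $\mu[V]$ of such measures, defined up to $\P$-null sets, is shift covariant if the joint law $Q=\P(\d V)\mu[V](\d\eta)$ is invariant under all shifts $\tau_x$.
\end{definition}

The $\eta$-marginal of $Q$ is the annealed measure. If the gradients are integrable, the tilt is the vector $(Q(\eta_{0,e_1}),Q(\eta_{0,e_2}))$. Our gradients need not be integrable, so we use the following notion. Let $\Ecal_n(M)$ be the event that $|\p-\p(0)|\le M$ on some $n$-circuit.

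\begin{definition}[Flat measure]
A shift covariant gradient Gibbs measure is flat if $Q(\Ecal_n(\eps n))\to1$ as $n\to\infty$ for every $\eps>0$.
\end{definition}

\begin{lemma}\label{le:flat}
If the annealed measure is ergodic and has integrable gradients and zero tilt, then $\mu$ is flat.
\end{lemma}
\begin{proof}
By Birkhoff's theorem $(\p(ke_i)-\p(0))/k$ converges almost surely as $|k|\to\infty$. The limit is invariant under $\tau_{e_i}$. It is also invariant under the other unit shift, because a single gradient divided by $k$ tends to zero in probability. So the limit equals its mean, which is zero. Hence $n^{-1}\max_{|k|\le4n}|\p(ke_i)-\p(0)|\to0$ in probability. By shift invariance this applies to the four sides of $\partial\Lambda_{2n}$ and to a segment joining the origin to one of them.
\end{proof}

Some assumption on $\nu$ is necessary in view of \cite{BK}. We work with either of the following.
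\begin{itemize}
\item[(A)] $\nu$-almost every potential has the form \eqref{eq:GM}, and $\supp\nu$ contains two potentials $U,U'$ such that $U'-U$ is strictly increasing on $[0,\infty)$.
\item[(B)] There are $U_*\in\Vcal$ and a dense subset $\Wcal$ of the even functions in $C_0(\R)$ such that, for each $W\in\Wcal$, we have $U_*+t(W-W(0))\in\supp\nu$ for infinitely many $t\in[-1,1]$.
\end{itemize}

\begin{theorem}\label{th:main}
Assume (A) or (B).
\begin{enumerate}
\item[(a)] There is exactly one flat shift covariant gradient Gibbs measure $\mu$. Its joint law with the disorder is ergodic. Almost surely $\mu[V]$ is invariant under $\eta\mapsto-\eta$ and satisfies, for all $e$ and $s\ge0$,
\begin{align}\label{eq:tail}
\mu[V](|\eta_e|>s)\le \mathrm t(w_e,s):=\frac{\int_s^\infty w_e}{\int_0^\infty w_e}.
\end{align}
\item[(b)] If $\E\int_0^\infty \mathrm t(w_e,s)\,\d s<\infty$, then $\mu$ is the unique shift covariant gradient Gibbs measure whose annealed measure is ergodic and has integrable gradients and zero tilt.
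\item[(c)] If $\E V_e(s)=o(s)$ as $s\to\infty$, then every shift covariant gradient Gibbs measure with integrable gradients equals $\mu$. In particular, none has nonzero tilt.
\end{enumerate}
\end{theorem}

The first corollary recovers \cite[Theorem 2.6]{BC} without its moment assumptions. It was expected there that two moments of the gradients suffice for uniqueness. One moment is enough.

\begin{corollary}
Let $\rho$ be a measure on $(0,\infty)$ that is not concentrated on one point. Let $\xi_e$ be i.i.d.\ and not constant, with $\int\rho(\d\kappa)e^{\xi_e\kappa}(1+\kappa^{-1/2})<\infty$ almost surely. Then Theorem~\ref{th:main} applies to
\begin{align*}
e^{-V_e(s)}\propto\int\rho(\d\kappa)\,e^{\xi_e\kappa}e^{-\kappa s^2/2}.
\end{align*}
If $\rho$ has compact support in $(0,\infty)$, then (b) applies and the annealed measure of $\mu$ has all moments.
\end{corollary}
\begin{proof}
For $s>0$ the derivative of $V_e$ at $s$ is $s$ times the mean of $\kappa$ under the measure proportional to $e^{(\xi_e-s^2/2)\kappa}\rho(\d\kappa)$. This mean is strictly increasing in $\xi_e$, which gives (A). For compact support, $w_e/\int w_e$ is a mixture of centered Gaussian densities with uniformly bounded variances. Now use \eqref{eq:tail}.
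\end{proof}

If $\rho$ is a point mass, the model is the Gaussian free field. The proof for (A) still applies, because the ordered pair is only used for Proposition~\ref{pr:A}, which is then trivial.

The second corollary shows that arbitrarily weak disorder suffices for a general monotone potential. Fix a sequence $W_k$ of smooth, even, compactly supported functions that are constant near zero and dense among the even functions in $C_0(\R)$.

\begin{corollary}
Let $U_*\in\Vcal$ have a continuous positive derivative on $(0,\infty)$, and let $\xi_{e,k}$ be i.i.d.\ uniform on $[-1,1]$. If the numbers $\eps_k>0$ are sufficiently small, then Theorem~\ref{th:main} applies to
\begin{align*}
V_e=U_*+\sum_{k\ge1}\eps_k\,\xi_{e,k}\,(W_k-W_k(0)).
\end{align*}
\end{corollary}
\begin{proof}
Require $\eps_k\|W_k\|_\infty\le2^{-k}$ and $\eps_k|\partial_sW_k|\le2^{-k-1}\partial_sU_*$ on $(0,\infty)$. Then $(\xi_{e,k})_k\mapsto V_e$ maps $[-1,1]^{\mathbb N}$ continuously into $\Vcal$. Its image is $\supp\nu$, so (B) holds with $\Wcal=\{W_k\}$.
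\end{proof}

This covers, for example, $U_*(s)=\beta(s^2/8+1-\cos s)$ and all positive multiples of the potential in \cite{BK}, at every inverse temperature $\beta$. It also shows that (B) holds whenever $\supp\nu=\Vcal$. Such laws form a dense $G_\delta$ set for the weak topology, so (B) is generic.

Two questions remain open. We prove nothing about nonzero tilt beyond part (c). We also do not know whether two ordered values of the disorder suffice outside the class \eqref{eq:GM}.

\section{Mixtures of log-concave models}\label{sec:mix}

We call a function $\Psi\ge0$ on a finite dimensional vector space \emph{centered} if it is an integral of even log-concave functions against a positive measure. This is the notion of unimodality of Kanter \cite{Ka}. A centered function is maximal at zero. Products of centered functions and their compositions with linear maps are centered. By Pr\'ekopa's theorem so are their marginals. On $\R$ the centered functions are, up to null sets, the mixtures of the functions $\1_{[-b,b]}$ with $0<b\le\infty$.

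Each $w_e$ is centered. Indeed,
\begin{align}\label{eq:hammock}
w_e(s)=\int\lambda_e(\d a)\,\1_{|s|\le a},\qquad \lambda_e([s,\infty))=w_e(s)\quad(s\ge0).
\end{align}
Here $\lambda_e$ is a probability measure on $(0,\infty)$ without atoms and with full support.

For positive, even, continuous, integrable functions $w,w'$ that decrease on $[0,\infty)$ we set
\begin{align*}
D(w,w')=\sup_{b>0}\Big|\ln\int_0^bw-\ln\int_0^bw'\Big|.
\end{align*}
We have $\int_0^bw\ge w(1)\min(b,1)$, and $|\int_0^bf|\le(\|f\|_\infty+\|f\|_1)\min(b,1)$ for any $f$. Thus $D$ is finite and defines a continuous function on $\Vcal\times\Vcal$.

\begin{lemma}\label{le:edge}
If $\Psi$ is centered and $L$ is a linear form, then
\begin{align*}
\int\Psi\,w'(L)\le e^{D(w,w')}\int\Psi\,w(L),\qquad
\int\Psi\,w(L)\1_{|L|>s}\le \mathrm t(w,s)\int\Psi\,w(L).
\end{align*}
\end{lemma}
\begin{proof}
For $L=0$ let $b\to0$ in the definition of $D$. Otherwise integrate over the kernel of $L$. This reduces both claims to $\Psi=\1_{[-b,b]}$ on $\R$, where they are immediate.
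\end{proof}

A probability measure $\gamma$ on gradient fields on a box $B$ is \emph{centered for $V$} if it has a density
\begin{align}\label{eq:centered}
Z^{-1}\,\Psi(\p_{\partial B})\prod_{e\in\Edge(B)}w_e(\eta_e)
\end{align}
with a centered function $\Psi$ on $\R^{\partial B}/\R$. For finite connected $I$ let $\mu^0_I$ be the free measure, whose density is proportional to $\prod_{e\in\Edge(I)}w_e(\eta_e)$. For a box $\Lambda$ let $\mu^1_\Lambda$ be the wired measure, for which $\p=0$ on $\partial\Lambda$. The marginals of these measures on boxes in $I$, respectively in $\Lambda\setminus\partial\Lambda$, are centered.

If $V'$ differs from $V$ on finitely many edges, we write
\begin{align*}
r_{V,V'}=\prod_e\frac{w_e'(\eta_e)}{w_e(\eta_e)},\qquad \gamma^{V'}=\frac{r_{V,V'}\,\gamma}{\gamma(r_{V,V'})}.
\end{align*}
Let $\Ccal_B$ be the closure of the set of pairs $(V,\gamma)$ with $V\in\Vcal^{\Edge(B)}$ and $\gamma$ centered for $V$. Measures carry the weak topology.

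\begin{lemma}\label{le:closure}
The map $(V,\gamma,V')\mapsto(\gamma(r_{V,V'}),\gamma^{V'})$ is well defined and continuous on $\Ccal_B\times\Vcal^{\Edge(B)}$. If $(V,\gamma)\in\Ccal_B$, then $(V',\gamma^{V'})\in\Ccal_B$ and
\begin{align}\label{eq:apriori}
|\ln\gamma(r_{V,V'})|\le\sum_eD(w_e,w_e'),\qquad\gamma(|\eta_e|>s)\le \mathrm t(w_e,s).
\end{align}
Moreover, $\gamma$ is a limit of measures that are centered for $V$ itself, and it satisfies the DLR equations in $B\setminus\partial B$.
\end{lemma}
\begin{proof}
For centered $\gamma$ the measure $\gamma^{V'}$ is centered for $V'$, and \eqref{eq:apriori} follows from Lemma~\ref{le:edge}, applied to one edge at a time.

Let $(V^k,\gamma_k,V'^k)\to(V,\gamma,V')$ with $\gamma_k$ centered for $V^k$. The corresponding ratios $r_k$ converge locally uniformly to $r=r_{V,V'}$. By \eqref{eq:apriori},
\begin{align*}
\gamma_k\big(r_k\1_{\max|\eta_e|>s}\big)\le e^{\sum_eD(w_e^k,w_e'^k)}\sum_e\mathrm t(w_e'^k,s).
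\end{align*}
This tends to zero as $s\to\infty$, uniformly in $k$. Hence $\gamma_k(r_kf)\to\gamma(rf)$ for bounded continuous $f$. This gives the continuity, and the next two claims pass to the closure.

The choice $V'^k=V$ approximates $\gamma$ by measures centered for $V$. These satisfy the DLR equations. The equations are preserved in the limit because, by dominated convergence, the Gibbs kernels are continuous in the boundary condition.
\end{proof}

To avoid moment assumptions we cut the lattice only along circuits on which the disorder is controlled.

\begin{lemma}\label{le:perc}
There are $p_0<1$ and $c,C>0$ such that the following holds if edges are open independently with probability at least $p_0$. With probability at least $1-Ce^{-cn}$ there is an $n$-circuit of length at most $50n$ such that all edges touching it are open.
\end{lemma}
\begin{proof}
Call a vertex open if its four edges are open. Vertices of equal parity are independent. So among $k$ given vertices more than half are closed with probability at most $2^k(4(1-p_0))^{k/4}$. Sum this over self-avoiding $*$-connected paths. For $p_0$ close to one we find that, with the stated probability, every such path across $\Lambda_{2n}\setminus\Lambda_n$ has at least $n/2$ open vertices. By planar duality there are then at least $n/2$ disjoint open $n$-circuits. The shortest has length at most $2|\Lambda_{2n}|/n\le50n$.
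\end{proof}

Fix a compact set $\Kcal_0\subset\Vcal$ with $\nu(\Kcal_0)\ge p_0$. From now on constants may depend on $\Kcal_0$. An $n$-circuit is \emph{good} if its length is at most $50n$ and $V_e\in\Kcal_0$ for all edges touching it. Let $\Ocal_n$ be the event that a good $n$-circuit exists.

\begin{lemma}\label{le:pin}
Let $I$ be a finite connected set containing a good $n$-circuit $S$. Consider a probability density $\Psi\prod_{e\in\Edge(I)}w_e(\eta_e)$ on $\R^I/\R$, where $\Psi$ is centered and does not depend on $\p_S$. Let $p(\zeta)$ be its integral over $\p_{I\setminus S}$ with $\p_S=\zeta$. Then
\begin{align*}
e^{-Cn}\le p(\zeta)\le e^{Cn}\qquad\text{for }\|\zeta\|_\infty\le1 .
\end{align*}
\end{lemma}
\begin{proof}
The function $p$ is a probability density on $\R^S/\R$. Removing one edge from $S$ leaves a path $P$, and $p=\Psi'\prod_{e\in P}w_e$ with $\Psi'$ centered. Since $\Psi'\le\Psi'(0)=p(0)$, we get $p\le p(0)$ and
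\begin{align*}
1\le p(0)\prod_{e\in P}\|w_e\|_1\le p(0)e^{Cn}.
\end{align*}

Now let $\|\zeta\|_\infty\le1$. An edge with both endpoints in $S$ contributes at least $w_e(2)$. An edge from $S$ to $y\in I\setminus S$ contributes at least $w_e(|\p(y)|+1)$. The quantity $D(w_e,w_e(|\cdot|+1))$ is bounded for $V_e\in\Kcal_0$. Applying Lemma~\ref{le:edge} on $\R^{I\setminus S}$ to each of these edges gives $p(\zeta)\ge e^{-Cn}p(0)$. Integrating over $\zeta$, with one coordinate fixed at zero, gives $p(0)\le e^{Cn}$.
\end{proof}

\begin{corollary}\label{co:surface}
Let $V\in\Ocal_n$, let $V'=V$ outside $\Edge(\Lambda_n)$, and let $B=\Lambda_{2n+1}$. If $(V,\gamma)$ and $(V,\gamma')$ belong to $\Ccal_B$, then
\begin{align*}
|\ln\gamma(r_{V,V'})-\ln\gamma'(r_{V,V'})|\le Cn .
\end{align*}
\end{corollary}
\begin{proof}
By Lemma~\ref{le:closure} we may assume that both measures are centered. Let $S$ be a good $n$-circuit. It is also good for $V'$. Let $Z_S(V)$ be the partition function of the region inside $S$ with $\p_S=0$. Let $p$ and $\hat p$ be the functions of Lemma~\ref{le:pin} for $\gamma$ and $\gamma^{V'}$. When $\p_S=0$, the integrals over the inside and the outside of $S$ factorize. Therefore
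\begin{align*}
\gamma(r_{V,V'})\,\hat p(0)=p(0)\,Z_S(V')/Z_S(V).
\end{align*}
So $\ln\gamma(r_{V,V'})$ is within $Cn$ of a number that does not depend on $\gamma$.
\end{proof}

We will use two kinds of extended measures, both marked by a tilde. Given $(V,\eta)$ we sample independent \emph{widths} $a_e$ with laws $\1_{a\ge|\eta_e|}\lambda_e(\d a)/w_e(\eta_e)$. Under $\tilde\mu^0_I$, and given the widths, the field is uniform on the polytope $\{|\eta_e|\le a_e\text{ for all }e\}$.

In case (A) we may instead sample independent \emph{conductances} $\kappa_e$ with laws $e^{-\kappa\eta_e^2/2}\rho_e(\d\kappa)/w_e(\eta_e)$, as in \cite{BK}. Here $\rho_e$ represents $V_e$ in \eqref{eq:GM}. By the continuity theorem for Laplace transforms, every element of $\supp\nu$ has such a representation and $\rho_e$ depends continuously on $V_e$. Given $\kappa$, the free and wired fields are centered Gaussian.

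Denote the $\kappa$-marginals by $\bar\mu^0_I$ and $\bar\mu^1_\Lambda$. Let $\bar\mu$ be one of them and let $B$ be a box in its domain. Then, in the stochastic order on $\kappa_{\Edge(B)}$,
\begin{align}\label{eq:sandwich}
\bar\mu^0_B\precsim\bar\mu(\,\cdot\mid\kappa_e,\ e\notin\Edge(B))\precsim\bar\mu^1_B .
\end{align}
This comparison is from \cite{B} and \cite[Section 3]{BC}, and it does not need compact support. Indeed, given the other conductances, $\kappa_e$ has law proportional to $(\kappa+C_e)^{-1/2}\rho_e(\d\kappa)$, read as $\rho_e$ if $C_e=\infty$. Here $C_e$ is the effective conductance between the endpoints of $e$ in the rest of the graph. This law increases with $C_e$. So \eqref{eq:sandwich} follows from Rayleigh monotonicity and Holley's inequality.

In particular $\bar\mu^0_B$ increases and $\bar\mu^1_B$ decreases as $B\uparrow\Z^2$. The weak limits satisfy $\bar\mu^0[V]\precsim\bar\mu^1[V]$.

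\section{Aizenman-Wehr argument for centered metastates}\label{sec:AW}

In case (B) no extremal states are available. We use metastates \cite{AW,NS}, and we allow a vanishing perturbation of the finite volume measures.

\begin{definition}[Admissible sequence]
Let $\Gamma_n[V]$ be measurable families of laws on gradient fields on $\Lambda_n$, for infinitely many $n$. The sequence is admissible if for each $\ell$ there are $\eps_n\to0$ with the following property. On every translate $B\subset\Lambda_n$ of $\Lambda_\ell$, the marginal of $\Gamma_n[V]$ is within total variation distance $\eps_n$ of a measure \eqref{eq:centered} in which $\Psi$ is centered and is a measurable function of $(V_e)_{e\notin\Edge(B)}$.
\end{definition}

Extend the fields to $\Z^2$ by setting $\p=\p(0)$ outside $\Lambda_n$. Let $X_n$ be uniform on $\Lambda_n$ and independent of $V$. By \eqref{eq:apriori} the laws of $(\tau_{X_n}V,\tau_{X_n}\Gamma_n[V])$ are tight. Every limit point $(V,\Gamma)$ has a shift invariant law. We call the conditional law $K_V$ of $\Gamma$ given $V$ a \emph{centered metastate}.

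\begin{lemma}\label{le:meta}
Almost surely $(V,\Gamma)$ restricted to $B$ belongs to $\Ccal_B$ for every box $B$. In particular $\Gamma$ is a gradient Gibbs measure for $V$. If $V'$ is obtained by resampling $V$ independently on a finite set, then almost surely $K_{V'}$ is the image of $K_V$ under $\Gamma\mapsto\Gamma^{V'}$.
\end{lemma}
\begin{proof}
Let $B$ contain the resampled edges. With probability tending to one, $B$ lies in the shifted copy of $\Lambda_n$. We may replace the marginal on $B$ by its centered approximation $\gamma_n[V]$ without changing the limit. The first claim follows because $\Ccal_B$ is closed.

The function $\Psi$ does not depend on the resampled edges, so $\gamma_n[V]^{V'}=\gamma_n[V']$. Since $(V,V')$ is exchangeable, the triples $(V,V',\gamma_n[V])$ and $(V',V,\gamma_n[V]^{V'})$ have the same law. By Lemma~\ref{le:closure} this persists in the limit, where the resampled potentials are independent of $(V,\Gamma)$. Now let $B\uparrow\Z^2$.
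\end{proof}

Thus the barycenter $\int K_V(\d\Gamma)\,\Gamma$ is a shift covariant gradient Gibbs measure. For two centered metastates $K,K'$ and a finite modification $V'$ of $V$ we define
\begin{align*}
c(V,V')=\int K_V(\d\Gamma)\ln\Gamma(r_{V,V'})-\int K'_V(\d\Gamma)\ln\Gamma(r_{V,V'}).
\end{align*}
By \eqref{eq:apriori} we have $|c(V,V')|\le2\sum_eD(w_e,w_e')$. The identity $\Gamma(r_{V,V''})=\Gamma(r_{V,V'})\Gamma^{V'}(r_{V',V''})$ and \eqref{eq:apriori} show that $c$ is continuous in the modified potentials. Together with Lemma~\ref{le:meta} the same identity gives
\begin{align}\label{eq:cocycle}
c(V,V'')=c(V,V')+c(V',V'')
\end{align}
for almost every resampled pair $(V,V')$ and all finite modifications $V''$.

\begin{theorem}\label{th:AW}
For almost every $V$ we have $c(V,V')=0$ for all finite modifications $V'$ with values in $\supp\nu$.
\end{theorem}
\begin{proof}
Fix a compact set $\Kcal\subset\Vcal$ with $\nu(\Kcal)>0$ and an element $U_\circ\in\Kcal$. Put $\omega_e=U_\circ$ if $V_e\in\Kcal$ and $\omega_e=V_e$ otherwise. Given $\omega$, the $V_e$ are independent. For $A\subset\Edge$ let $\Fcal_A$ be generated by all of $\omega$ and by $(V_e)_{e\in A}$. For finite $A$ let $V^A$ agree with $\omega$ on $A$ and with $V$ elsewhere. We set
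\begin{align*}
F_A=-c(V,V^A),\qquad \tilde F_A=\E(F_A|\Fcal_A)-\E(F_A|\Fcal_\emptyset).
\end{align*}

We first bound $\tilde F_A$ for $A=A_n=\Edge(\Lambda_n)$. We always have $|F_{A_n}|\le C_\Kcal n^2$. On $\Ocal_n$ we have $|F_{A_n}|\le Cn$ by Corollary~\ref{co:surface}. Since $\P(\Ocal_n^{\mathrm c})$ decays exponentially, it follows that
\begin{align}\label{eq:upper}
\P\big(|\tilde F_{A_n}|>3Cn\big)\to0 .
\end{align}

Next we compute the fluctuations. Let $V'$ be obtained by resampling $V_e$ conditionally on $\omega$. For $e\in A$ we have $(V')^A=V^A$, so \eqref{eq:cocycle} gives $F_A(V')-F_A(V)=c(V,V')$. Hence
\begin{align*}
\Delta_e:=F_A-\E(F_A|\Fcal_{\Edge\setminus\{e\}})=-\E(c(V,V')|V)
\end{align*}
does not depend on the set $A\ni e$. It is a bounded shift covariant function of $V$.

Order the edges lexicographically by their midpoints. By conditional independence, $\tilde F_A=\sum_{e\in A}Y_e^A$ with the bounded martingale differences
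\begin{align*}
Y_e^A=\E(\Delta_e|\Fcal_{\{f\in A:f\le e\}}).
\end{align*}
Put $Y_e=\E(\Delta_e|\Fcal_{\{f:f\le e\}})$. By martingale convergence and covariance, $\|Y_e^{A_n}-Y_e\|_2$ tends to zero as the distance of $e\in A_n$ from $\partial\Lambda_n$ tends to infinity. The ergodic theorem therefore gives, in $L^1$,
\begin{align*}
\frac1{|\Lambda_n|}\sum_{e\in A_n}(Y_e^{A_n})^2\to\sigma^2:=\E Y_{\{0,e_1\}}^2+\E Y_{\{0,e_2\}}^2 .
\end{align*}
For uniformly bounded martingale differences this convergence implies the central limit theorem \cite{Mc}. Thus $|\Lambda_n|^{-1/2}\tilde F_{A_n}$ converges in law to a centered normal variable with variance $\sigma^2$. By \eqref{eq:upper} the limit has bounded support, so $\sigma=0$.

Consequently all $Y_e$ vanish. So do their conditional expectations $Y_e^A$, and $\tilde F_A=0$ for every finite $A$. For $e\in A$ we obtain
\begin{align*}
\E(\Delta_e|\Fcal_A)=\tilde F_A-\E(\tilde F_A|\Fcal_{A\setminus\{e\}})=0 .
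\end{align*}
Letting $A\uparrow\Edge$ gives $\Delta_e=0$. Hence $F_A$ is almost surely $\Fcal_{\Edge\setminus A}$-measurable.

Finally, let $V'$ be an independent resampling of $V$ on $A$. By \eqref{eq:cocycle} we get $c(V,V')=0$ almost surely on the event that $V_e,V_e'\in\Kcal$ for all $e\in A$. Let $\nu(\Kcal)\to1$ and use the continuity of $c$ in $V'$.
\end{proof}

The theorem holds for every $\nu$. We now use the two assumptions.

\begin{proposition}\label{pr:A}
Under (A) we have $\bar\mu^0[V]=\bar\mu^1[V]$ almost surely.
\end{proposition}
\begin{proof}
The marginals of $\mu^0_{\Lambda_{2n}}$ and $\mu^1_{\Lambda_{2n}}$ on $\Lambda_n$ form admissible sequences. Let $(V,\Gamma_0,\Gamma_1)$ be a joint limit point, using the same shift for both. Fix an edge $e$. Let $V'$ and $V''$ be obtained by replacing $V_e$ with $U$ and $U'$, respectively. The function $h=e^{U-U'}$ is bounded and strictly decreasing on $[0,\infty)$. Theorem~\ref{th:AW} gives
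\begin{align}\label{eq:Aeq}
0=\E\big(c(V,V'')-c(V,V')\big)=\E\ln\frac{\Gamma_0^{V'}(h(\eta_e))}{\Gamma_1^{V'}(h(\eta_e))}.
\end{align}

In finite volume and given $\kappa$, the variable $\eta_e$ is centered Gaussian and its variance is the effective resistance across $e$. This resistance decreases in $\kappa$ and under wiring. By \eqref{eq:sandwich}, $|\eta_e|$ is therefore stochastically smaller under the wired measure for $V'$ than under the free one. By Lemma~\ref{le:closure} the order passes to $\Gamma_1^{V'}$ and $\Gamma_0^{V'}$. So the ratio in \eqref{eq:Aeq} is at most one, and hence equal to one. Since $h$ is strictly decreasing, the two laws of $|\eta_e|$ agree. The factor $r_{V,V'}$ is a function of $|\eta_e|$, so they also agree under $\Gamma_0$ and $\Gamma_1$.

The conditional mean of $e^{-\kappa_e}$ given $(V,\eta)$ is the bounded continuous function $w_e(\sqrt{\eta_e^2+2})/w_e(\eta_e)$. Hence, along the subsequence and with $B_n=\Lambda_{2n}+X_n$,
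\begin{align*}
0\le\E(\bar\mu^0-\bar\mu^1)(e^{-\kappa_e})\le\E(\bar\mu^0_{B_n}-\bar\mu^1_{B_n})(e^{-\kappa_e})\to0 .
\end{align*}
In a monotone coupling of $\bar\mu^0[V]$ and $\bar\mu^1[V]$ all conductances therefore coincide.
\end{proof}

\begin{proposition}\label{pr:B}
Under (B), the barycenters of any two centered metastates almost surely give the same law to $|\eta|=(|\eta_e|)_{e\in\Edge}$.
\end{proposition}
\begin{proof}
Fix $V$ as in Theorem~\ref{th:AW} and a box $B$. Put $A=\Edge(B)$ and $w_*=e^{-U_*}$. For positive even functions $h=(h_e)_{e\in A}$ let
\begin{align*}
\Phi(h)=\int(K_V-K'_V)(\d\Gamma)\,\ln\Gamma\Big(\prod_{e\in A}\frac{h_e(\eta_e)}{w_e(\eta_e)}\Big).
\end{align*}
This does not change if some $h_e$ is multiplied by a constant.

\emph{Step 1: analytic continuation.} Take $h_e=w_*e^{-t_eW_e}$ with $W_e\in\Wcal$. Let $V^*$ equal $U_*$ on $A$ and $V$ elsewhere. The integrand is
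\begin{align*}
\ln\Gamma(r_{V,V^*})+\ln\Gamma^{V^*}\big(e^{-\sum_et_eW_e(\eta_e)}\big).
\end{align*}
The first term is bounded by \eqref{eq:apriori}. The second is holomorphic on the set where $\sum_e|\operatorname{Im}t_e|\,\|W_e\|_\infty<1$, and it is locally bounded there uniformly in $\Gamma$. So $\Phi$ is real analytic in $t\in\R^A$. By (B) and Theorem~\ref{th:AW} it vanishes on a product of infinite bounded sets, and hence for all $t$.

By density and dominated convergence, $\Phi((w_*e^{-W_e})_e)=0$ for all bounded continuous even $W_e$. Let $g_e:\R\to[\frac12,\frac32]$ be continuous and even. We may choose $h_e=g_e\cdot\operatorname{median}(w_*/m,w_e,mw_*)$ with $m\ge1$. The median lies between $w_e\wedge w_*$ and $w_e\vee w_*$, and both of these come from potentials in $\Vcal$. By \eqref{eq:apriori}, dominated convergence applies to both integrals as $m\to\infty$. We obtain
\begin{align}\label{eq:products}
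\int(K_V-K'_V)(\d\Gamma)\,\ln\Gamma\Big(\prod_{e\in A}g_e(\eta_e)\Big)=0 .
\end{align}

\emph{Step 2: resonance.} Choose real numbers $\alpha_P$, indexed by the plaquettes of $B$, that are linearly independent over $\mathbb Q$. Write the plaquette condition as $\sum_{e\in P}\epsilon_{P,e}\eta_e=0$ with $\epsilon_{P,e}=\pm1$, and set $j_e=\sum_{P\ni e}\epsilon_{P,e}\alpha_P$. For $\sigma\in\{-1,0,1\}^A$ consider the linear form
\begin{align*}
L_\sigma(\p)=\sum_{e\in A}\sigma_ej_e\eta_e=\sum_P\alpha_P\sum_{e\in P}\sigma_e\epsilon_{P,e}\eta_e .
\end{align*}
The inner sums are forms in $\p$ with integer coefficients. Hence $L_\sigma=0$ if and only if each of them vanishes, that is, if and only if $\sigma$ is constant on each plaquette. Neighboring plaquettes share an edge, so this means that $\sigma$ is constant on $A$.

Let $u_e:\R\to[-1,1]$ be continuous and even, and take $g_e(s)=1+\frac12u_e(s)\cos(kj_es)$. Then
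\begin{align*}
\prod_{e\in A}g_e(\eta_e)=\sum_\sigma e^{ikL_\sigma(\p)}\prod_{e:\sigma_e\ne0}\frac{u_e(\eta_e)}4 .
\end{align*}
The marginal of the Gibbs measure $\Gamma$ on $B$ is absolutely continuous. By the Riemann-Lebesgue lemma only the three constant $\sigma$ contribute as $k\to\infty$. The logarithms in \eqref{eq:products} are bounded, so
\begin{align*}
\int(K_V-K'_V)(\d\Gamma)\,\ln\Big(1+2\cdot4^{-|A|}\,\Gamma\Big(\prod_{e\in A}u_e(\eta_e)\Big)\Big)=0 .
\end{align*}
Multiply one $u_e$ by $t$ and differentiate at $t=0$. We find that the barycenters agree on $\prod_eu_e(\eta_e)$. These functions determine the law of $|\eta|$.
\end{proof}

\section{Relation between flat measures and free boundary measures}\label{sec:rel}

A general flat measure is not known to come from a centered metastate. We connect the two by a large deviation estimate.

On $\Ocal_n$ let $S_n$ be the first good $n$-circuit in a fixed enumeration, and let $I_n$ be the set of vertices on or inside it. Off $\Ocal_n$ put $I_n=\Lambda_{2n}$. The set $I_n$ does not depend on the potentials in $\Edge(\Lambda_n)$. We write $\mu_n=\mu^0_{I_n}$. Let $\pi_n(R)$ be the probability, under $\lambda=\bigotimes_e\lambda_e$, that every path from $\Lambda_{2n}$ to $\Z^2\setminus\Lambda_{3n}$ has $\sum a_e\ge R$.

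\begin{lemma}\label{le:glue}
Let $V\in\Ocal_n$, let $\mu$ be any gradient Gibbs measure for $V$, and let $M\ge1$ and $0<\delta\le\frac12$. For every event $E$ that depends only on the gradients in $\Lambda_n$,
\begin{align}\label{eq:glue}
\mu\big(E\cap\Ecal_{3n}(M)\big)\le\frac{M\,(C/\delta)^{Cn}\,e^{C\delta n^2}}{\pi_n(2M/\delta)}\;\mu_n(E).
\end{align}
\end{lemma}
\begin{proof}
Write $S=S_n$, $I=I_n$ and $m=2M$.

\emph{Step 1: conditioning on a circuit.} Normalize the heights by $\p(z)=0$ for some $z\notin\Lambda_{6n}$. For $t\in M\Z$ let $S'_t$ be the outermost $3n$-circuit on which $|\p-t|\le m$, if there is one. The event $\{S'_t=S'\}$ does not depend on the heights strictly inside $S'$. On $\Ecal_{3n}(M)$ there is a $t$ such that $S'_t$ exists and $|\p(0)-t|\le M$. For any field, $S'_t$ exists for at most $5|\Lambda_{6n}|$ values of $t$.

By the DLR equations it therefore suffices to bound $\mu^\psi(E\cap\{|\p(0)|\le M\})$ by the right hand side of \eqref{eq:glue}. Here $\mu^\psi$ is the Gibbs measure inside a fixed $3n$-circuit $S'$ with boundary values $\|\psi\|_\infty\le m$.

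Let $J$ be the set of vertices strictly between $S$ and $S'$, let $N=|J|\le Cn^2$, and let $T$ be the set of edges touching $J$. For boundary values $b=(\psi,\zeta)$ on $(S',S)$ let $Y_a(b)$ be the volume of
\begin{align*}
\{\p\in\R^J:\ |\eta_e|\le a_e\text{ for all }e\in T\},
\end{align*}
and let $Y=\int\lambda(\d a)Y_a$. By \eqref{eq:hammock}, the density of $\p_I$ under $\mu^\psi$ is proportional to $Y(\psi,\p_S)\prod_{e\in\Edge(I)}w_e(\eta_e)$.

\emph{Step 2: fixed widths.} Let $d_a$ be the path distance along edges of $T$ with lengths $a_e$. We use three properties:
\begin{align}
Y_a(b)&\le Y_a(0),\label{eq:Y1}\\
Y_a(b)\,Y_a(b')&\le Y_a(b\vee b')\,Y_a(b\wedge b'),\label{eq:Y2}\\
Y_a((1-\delta)b+\delta b')&\ge(1-\delta)^NY_a(b)\quad\text{if $b'$ is $1$-Lipschitz for $d_a$.}\label{eq:Y3}
\end{align}
The first holds because $Y_a$ is even and log-concave. For the second, note that maxima and minima preserve the constraints. Then use the four functions theorem \cite{KR}: if nonnegative functions on $\R^N$ satisfy $f_1(x)f_2(y)\le f_3(x\vee y)f_4(x\wedge y)$, then $\int f_1\int f_2\le\int f_3\int f_4$. For the third, extend $b'$ to a $1$-Lipschitz function $\p'$ and use the map $\p\mapsto(1-\delta)\p+\delta\p'$.

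Let $\Acal$ be the intersection of the event defining $\pi_n(m/\delta)$ with the event that $a_e\ge1$ for all $e\in T$ touching $S$. Let $a\in\Acal$. Then $d_a(S,S')\ge m/\delta$, so \eqref{eq:Y3} gives $Y_a(\pm m,0)\ge(1-\delta)^NY_a(0)>0$. For any $\zeta$, \eqref{eq:Y2} and \eqref{eq:Y1} give
\begin{align*}
Y_a(\psi,\zeta)\,Y_a(-m,0)&\le Y_a(\psi,\zeta\vee0)\,Y_a(0),\\
Y_a(\psi,\zeta\vee0)\,Y_a(m,0)&\le Y_a(0)\,Y_a(\psi,0).
\end{align*}
Thus $Y_a(\psi,\zeta)\le(1-\delta)^{-2N}Y_a(\psi,0)$.

Suppose that $Y_a(\psi,0)>0$, so that $\psi$ is $1$-Lipschitz, and let $\|\zeta'\|_\infty\le\delta/2$. Distinct points of $S$ have distance at least one, and $m+\frac12\le m/\delta$. So $(\psi,\zeta'/\delta)$ is $1$-Lipschitz, and \eqref{eq:Y3} gives $Y_a(\psi,\zeta')\ge(1-\delta)^NY_a(\psi,0)$. This is trivially true if $Y_a(\psi,0)=0$. Altogether,
\begin{align*}
Y_a(\psi,\zeta)\le(1-\delta)^{-3N}Y_a(\psi,\zeta')\qquad\text{for }a\in\Acal .
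\end{align*}

\emph{Step 3: averaging.} Both $\Acal$ and $Y_a$ are increasing in $a$. Harris' inequality gives $\lambda(\Acal)\ge e^{-Cn}\pi_n(m/\delta)$ and
\begin{align}\label{eq:Yfinal}
\lambda(\Acal)\,Y(\psi,\zeta)\le\int_\Acal\lambda(\d a)\,Y_a(\psi,\zeta)\le e^{C\delta n^2}\,Y(\psi,\zeta').
\end{align}
Let $p$ be the function of Lemma~\ref{le:pin} for $\mu_n$. In the numerator below we integrate over $\p(0)\in[-M,M]$. In the denominator we keep only the fields with $\|\p_S\|_\infty\le\delta/2$. This gives
\begin{align*}
\mu^\psi\big(E\cap\{|\p(0)|\le M\}\big)\le\frac{2M\,\mu_n(E)\,\sup_\zeta Y(\psi,\zeta)}{\int_{\|\zeta'\|_\infty\le\delta/2}Y(\psi,\zeta')\,p(\zeta')\,\d\zeta'} .
\end{align*}
The claim follows from \eqref{eq:Yfinal}, Lemma~\ref{le:pin} and $|S|\le50n$.
\end{proof}

Extend all measures by widths or, in case (A), by conductances. Let $G$ be a bounded local function of the potentials, the gradients and these extra variables. Let $G_n$ be the sum of those translates of $G$ that involve only edges of $\Edge(\Lambda_n)$. We define
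\begin{align*}
P(G)=\limsup_{n\to\infty}\frac{\E\ln\tilde\mu_n(e^{G_n})}{|\Lambda_n|},\qquad P'(G)=\limsup_{\theta\downarrow0}\frac{P(\theta G)}\theta .
\end{align*}

\begin{lemma}\label{le:pressure}
Let $Q$ be the joint law of a shift covariant gradient Gibbs measure. Assume either that it is flat, or that it has integrable gradients and $\E V_e(s)=o(s)$. Then $\tilde Q(G)\le P'(G)$ for all bounded local $G$.
\end{lemma}
\begin{proof}
Fix $\eps>0$ and choose $\delta$ such that $C\delta\le\eps/2$ in \eqref{eq:glue}. We claim that there is $L>0$ such that
\begin{align*}
\liminf_n Q(\Ecal_{3n}(Ln))>1-\eps\qquad\text{and}\qquad n^{-2}\ln\pi_n(2Ln/\delta)\to0\ \text{ in probability.}
\end{align*}

Under $\P(\d V)\lambda(\d a)$ the widths are i.i.d.\ and positive. Counting paths as in Lemma~\ref{le:perc} gives $c_0>0$ with $\E\pi_n(c_0n)\to1$. In the flat case we can thus take $L=c_0\delta/2$.

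In the second case, sum $|\eta_e|$ along $\partial\Lambda_{6n}$ and along a segment joining it to the origin. Markov's inequality gives the first claim for large $L$. Moreover $\pi_n(R)\ge\prod w_e(R)$, with the product over the $O(n)$ edges leaving $\Lambda_{2n}$. So $\E|\ln\pi_n(2Ln/\delta)|\le Cn\,\E V_e(2Ln/\delta)=o(n^2)$.

By Lemma~\ref{le:glue}, for large $n$ there is thus an event $\mathcal D_n$ of $(V,\eta)$ with $Q(\mathcal D_n)\ge1-\eps$ and $\mu[V](E\cap\mathcal D_n)\le e^{\eps n^2}\mu_n(E)$ for all events $E$ in $\Lambda_n$. The same bound holds for the extended measures, since both are extended by the same kernel. Markov's inequality gives
\begin{align*}
\tilde Q\big(G_n>\ln\tilde\mu_n(e^{G_n})+2\eps n^2\big)\le\eps+e^{-\eps n^2}.
\end{align*}
Both $G_n$ and $\ln\tilde\mu_n(e^{G_n})$ are bounded by $Cn^2\|G\|_\infty$. Take expectations, then let $n\to\infty$ and $\eps\to0$. This gives $\tilde Q(G)\le P(G)$, which we apply to $\theta G$.
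\end{proof}

To estimate $P'(G)$, let $\tilde\Gamma_{n,\theta}$ be the probability measure proportional to $e^{\theta G_n}\tilde\mu_n$. By Jensen's inequality, $\ln\tilde\mu_n(e^{\theta G_n})\le\theta\,\tilde\Gamma_{n,\theta}(G_n)$. Hence there are $\theta_k\downarrow0$ and $n_k\uparrow\infty$ such that
\begin{align}\label{eq:tilted}
P'(G)\le\lim_{k\to\infty}\frac{\E\,\tilde\Gamma_{n_k,\theta_k}(G_{n_k})}{|\Lambda_{n_k}|}.
\end{align}
For a box $B$ of fixed size, deleting from $G_n$ all terms that involve an edge of $\Edge(B)$ changes the density of $\tilde\Gamma_{n,\theta}$ by a factor $e^{O(\theta)}$. This is uniform in $n$, in $V$ and in the position of $B$.

We also use the following concentration inequality \cite{Le}. Suppose that a probability measure $\gamma$ on a Euclidean space has a density of the form $e^{-\theta|x|^2}$ times a log-concave function. Then every $L$-Lipschitz function $F$ satisfies
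\begin{align}\label{eq:conc}
\gamma(e^{F})\le\exp\big(\gamma(F)+L^2/(4\theta)\big).
\end{align}

Finally, fix a centered metastate obtained from the sequence $\mu^0_{\Lambda_n}$, and let $Q^0$ be the joint law of its barycenter. It is symmetric under $\eta\mapsto-\eta$ and satisfies \eqref{eq:tail}.

\begin{proof}[Proof of Theorem~\ref{th:main} (Uniqueness)]
We show that at most one joint law $Q$ satisfies the hypothesis of Lemma~\ref{le:pressure}.

\emph{Case (A).} We extend by conductances. Let $G=\pm g(V)h(\kappa)$, where $g\ge0$ is bounded and local and $h$ is bounded, continuous, local and increasing. Under $\tilde\Gamma_{n,\theta}$, the conditional law of the conductances in a translate of $\Lambda_\ell$ given the others differs from that under $\tilde\mu_n$ by a factor $e^{O(\theta)}$. So Lemma~\ref{le:pressure}, \eqref{eq:tilted} and \eqref{eq:sandwich} give, for large $\ell$,
\begin{align*}
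\E\big(g\,\bar\mu^0_{\Lambda_\ell}(h)\big)\le\tilde Q(gh)\le\E\big(g\,\bar\mu^1_{\Lambda_\ell}(h)\big).
\end{align*}
By Proposition~\ref{pr:A}, the law of $(V,\kappa)$ under $\tilde Q$ is $\P(\d V)\bar\mu^0[V](\d\kappa)$.

It remains to recover the gradients. Let $H=g(V,\kappa)h(\eta)$, where $g$ and $h$ are bounded and local and $h$ is Lipschitz. Assume that $g$ vanishes unless the conductances on the edges used by $h$ exceed a positive constant. Such functions determine $\tilde Q$. Let $\bar H$ be the average of the translates of $H$ that involve only edges of $\Edge(\Lambda_\ell)$. It is $C/\ell$-Lipschitz in the variables $x_e=\sqrt{\kappa_e}\,\eta_e$ for the Euclidean norm. Let $H^\ell(V,\kappa)$ be the mean of $\bar H$ under the free Gaussian field on $\Lambda_\ell$ with conductances $\kappa$.

Under $\tilde\mu_n$ and given $\kappa$, the vector $x$ is standard Gaussian on a subspace. Let $B\subset\Lambda_n$ be a translate of $\Lambda_\ell$. On its range, $x_{\Edge(B)}$ has inverse covariance $1+N$, where $N\ge0$ is a quadratic form in $\p_{\partial B}$. So $N$ has rank at most $|\partial B|$. We obtain the free Gaussian field on $B$ by adding an independent centered Gaussian vector with covariance $1-(1+N)^{-1}$, whose trace is at most $|\partial B|$. Hence every translate of $G=\pm(\bar H-H^\ell)$ in $G_n$ has conditional mean at most $C\ell^{-1/2}$.

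The function $G_n$ is $C_\ell n$-Lipschitz in $x$, so \eqref{eq:conc} gives $P(\theta G)\le C\theta\ell^{-1/2}+C_\ell\theta^2$. By Lemma~\ref{le:pressure},
\begin{align*}
|\tilde Q(H)-\tilde Q(H^\ell)|\le C\ell^{-1/2}.
\end{align*}
Thus $\tilde Q(H)$ is determined by the law of $(V,\kappa)$.

\emph{Case (B).} We extend by widths and show that $Q=Q^0$. Put $q=\sum_{i=1,2}(\eta_{0,e_i}/a_{0,e_i})^2$, which is at most $2$. Let $G$ be either $-q$ or a bounded continuous local function of $(V,a)$. We claim that
\begin{align}\label{eq:PB}
P'(G)\le\tilde Q^0(G).
\end{align}

Delete from $G_n$ the terms that involve $\Edge(B)$. Given the widths, the factors that belong to edges outside $\Edge(B)$ are even and log-concave in $\p$. Neither these factors nor $I_n$ depend on the potentials in $\Edge(B)$. Hence the $\eta$-marginals on $\Lambda_{n_k}$ of the measures in \eqref{eq:tilted} form an admissible sequence. Let $K$ be a centered metastate obtained from it.

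Let $\hat G$ be the mean of $G$ under the kernel that samples the widths. It is a bounded continuous function of $(V,|\eta|)$, because $\lambda_e$ has no atoms and depends continuously on $V_e$. Replacing a translate of $G$ by that of $\hat G$ changes its mean under $\tilde\Gamma_{n,\theta}$ by $O(\theta)$. So the limit in \eqref{eq:tilted} equals $\E\int K_V(\d\Gamma)\Gamma(\hat G)$. By Proposition~\ref{pr:B} this is $Q^0(\hat G)$, which proves \eqref{eq:PB}.

Apply \eqref{eq:PB} and Lemma~\ref{le:pressure} to $\pm G(V,a)$. It follows that $(V,a)$ has the same law under $\tilde Q$ and $\tilde Q^0$. Given $V$, the widths on a finite set $A$ have the density
\begin{align*}
a\mapsto\mu[V]\Big(\prod_{e\in A}\frac{\1_{|\eta_e|\le a_e}}{w_e(\eta_e)}\Big)
\end{align*}
with respect to $\bigotimes_{e\in A}\lambda_e$. This is the distribution function of a locally finite measure, so it is determined by its values on a dense set. Since the $\lambda_e$ have full support, $(V,|\eta|)$ has the same law under $Q$ and $Q^0$. In particular $\tilde Q(q)=\tilde Q^0(q)$.

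Next we show that $Q$ is symmetric. Let $H=g(V,a)h(\eta)$, where $g$ and $h$ are bounded and local and $h$ is odd and Lipschitz. Assume that $g$ vanishes unless the widths on the edges used by $h$ are below a constant. Then $H_{n-1}$ is $Cn$-Lipschitz in $x=(\eta_e/a_e)_{e\in\Edge(\Lambda_{n-1})}$, and $|H_n-H_{n-1}|\le Cn$. Under the measure proportional to $e^{-\theta q_n}\tilde\mu_n$ and given $a$, the law of $x$ is symmetric. By Pr\'ekopa's theorem it satisfies the hypothesis of \eqref{eq:conc} on the subspace of possible values of $x$. Therefore, for $t\in\R$,
\begin{align*}
P(\theta(tH-q))\le C\theta t^2+P(-\theta q).
\end{align*}
Lemma~\ref{le:pressure} and \eqref{eq:PB} now give $t\tilde Q(H)-\tilde Q(q)\le Ct^2-\tilde Q^0(q)$. So $t\tilde Q(H)\le Ct^2$ for all $t$, and $\tilde Q(H)=0$. Hence $\mu[V]$ is almost surely symmetric.

For Lebesgue almost every gradient field on a box, $|\eta|$ determines $\eta$ up to a global sign. Indeed, a nonconstant change of signs on a plaquette preserves the plaquette condition only on a hyperplane. So a symmetric absolutely continuous law is determined by the law of $|\eta|$. We conclude that $Q=Q^0$.
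\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} (Existence)]
We show that $Q^0$ is flat. Consider $\tilde\mu^0_B$, extended by widths, for a box $B$.

Given the other widths, $a_e$ has law proportional to $\lambda_e(\d a)\int_0^af$ for an even log-concave function $f$. Since $a^{-1}\int_0^af$ is nonincreasing, this law is dominated by the probability measure proportional to $a\,\lambda_e(\d a)$. The latter exists because $\int a\,\lambda_e(\d a)=\int_0^\infty w_e<\infty$. After averaging over $V$, the widths are therefore dominated by finite i.i.d.\ variables $\hat a_e$ whose law does not depend on $B$.

Given all widths, let $v(x,y)$ be the variance of $\p(x)-\p(y)$, which has mean zero. If we set $\p(y)=0$, the field is uniform on a set that is closed under maxima and minima. By the FKG inequality \cite{KR}, $\p(x)$ and $\p(z)$ are then nonnegatively correlated. Thus $v(x,z)\le v(x,y)+v(y,z)$, and
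\begin{align}\label{eq:path}
v(x,z)\le\sum_{e\in P}a_e^2\qquad\text{for every path $P$ in $B$ from $x$ to $z$.}
\end{align}

Let $\Acal_n$ be the decreasing event that there is an $n$-circuit of length at most $50n$ on which $a_e\le L$, together with a path from the origin to this circuit with $\sum a_e^2\le Ln$. For any finite nonnegative i.i.d.\ edge weights on $\Z^2$, the passage time from $0$ to $ne_1$ divided by $n$ converges in probability to a finite constant \cite{CD}. A path from $0$ to $3ne_1$ meets every $n$-circuit. Together with Lemma~\ref{le:perc} this shows that, for large $L$, the probability $p_n$ that $\hat a\in\Acal_n$ tends to one.

Suppose that $\Acal_n$ is realized inside $B$. Then $v(0,x)\le C_Ln$ on the circuit by \eqref{eq:path}. Choose $O(L/\eps)$ points on the circuit such that each of its vertices is within $\eps n/(2L)$ steps of one of them. Chebyshev's inequality at these points shows that $\Ecal_n(\eps n)$ fails with conditional probability at most $C_{L,\eps}/n$. The event $\Ecal_n(\eps n)$ is closed, so letting the box grow gives
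\begin{align*}
Q^0(\Ecal_n(\eps n))\ge p_n-C_{L,\eps}/n\to1 .
\end{align*}

Ergodicity follows from uniqueness, as in \cite{CK2,BC}. Let $\Acal$ be a shift invariant event of $(V,\eta)$ with $Q^0(\Acal)>0$. Approximate it by local events and shift these far away. This shows that, up to null sets, $\Acal$ does not depend on the gradients in any given box. So $Q^0(\cdot|\Acal)$ satisfies the DLR equations. Its $V$-marginal is shift invariant and absolutely continuous with respect to $\P$, and hence equals $\P$. It is also flat. By uniqueness it equals $Q^0$, so $Q^0(\Acal)=1$.

This proves (a). Part (b) follows from (a) and Lemma~\ref{le:flat}, since \eqref{eq:tail} gives integrability and symmetry gives zero tilt. Part (c) follows because the uniqueness proof covers both alternatives of Lemma~\ref{le:pressure}.
\end{proof}

\end{document}
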